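\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\mathscr{D}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\Op}{\mathsf{O}^{+}}
\newcommand{\Om}{\mathsf{O}^{-}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\uH}{\underline{H}}
\newcommand{\uP}{\underline{P}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\rh}{\mathrm{rh}}
\newcommand{\eu}{\mathsf{eu}}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\KZ}{KZ}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
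\DeclareMathOperator{\Ss}{SS}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{A Riemann--Hilbert correspondence for Cherednik algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Riemann--Hilbert correspondence for sheaves of Cherednik algebras $\sH_{\omega,c}(X,W)$, valid for every value of the parameter $c$. Regular holonomic modules are equivalent to perverse sheaves on $X/W$ with an action of a constructible sheaf of Schur algebras, and there is a corresponding equivalence of derived categories. The Schur algebras are determined by monodromy. For generic $c$ they are given by the Hecke relations, and on symmetric powers of a curve they are $q$-Schur algebras. This solves a problem of Bellamy, Etingof and Thompson and proves a corrected form of the equivalence they predicted.

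The proof rests on an exact faithful functor from modules over the Cherednik algebra to $\dd$-modules. As an application, we show that two rational Cherednik algebras are Morita equivalent whenever their categories $\mc{O}$ are equivalent compatibly with the Knizhnik--Zamolodchikov functors.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $W$ be a finite group acting faithfully on a smooth connected complex variety $X$, with quotient map $\pi\colon X\to Y=X/W$. The sheaves of Cherednik algebras $\sH=\sH_{\omega,c}(X,W)$ on $Y$, constructed in \cite{EG,Et}, are deformations of $\dd_X\rtimes W$. Holonomic modules over them were defined by Losev \cite{LoB} and studied in \cite{ThH,BET}. When $\omega$ and $c$ vanish, the theorem of Kashiwara and Mebkhout identifies regular holonomic modules with $W$-equivariant perverse sheaves.

Bellamy, Etingof and Thompson \cite[\S7.4]{BET} define regular singularities for arbitrary $c$. They predict that de Rham complexes are constructible and that, for generic $c$, the de Rham functor is an equivalence onto the equivariant constructible derived category. They also pose the problem of describing the image of the abelian category of regular holonomic modules. We answer these questions by proving a Riemann--Hilbert correspondence for \emph{every} $c$. The target has to be changed, since equivariant sheaves are the wrong category even for generic $c$ (Remark~\ref{rem:wrong}).

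Throughout, the twist $\omega$ is a complex linear combination of classes of line bundles on $Y$. There is no condition on $c$.

\subsection{The Schur stack}

The classical de Rham complex of $M$ is $\Omega_X\otimes^L_{\dd}M$. We replace the single right module $\Omega_X$ by a stack of them. Call a right $\sH^{\an}$-module \emph{lisse} if it is coherent over the sheaf of holomorphic functions. The germs of lisse modules at $\pi(x)$ form a copy of category $\mc{O}$ for $(T_xX,W_x)$. The \emph{Schur stack} $\sP$ consists of the lisse modules all of whose germs are projective in these categories.

Locally $\sP$ has a generator $P$. The stalks of $\sS=\mc{E}nd(P)$ are the generalized $q$-Schur algebras of \cite{GGOR}. A \emph{$\sP$-module} $\mc{F}$ assigns a sheaf $\mc{F}(Q)$ to each local object $Q$ of $\sP$, linearly and compatibly with restriction. Locally this is just a sheaf of $\sS$-modules. We call a complex of $\sP$-modules constructible, or perverse, if the complexes $\mc{F}(Q)$ are so in the usual sense.

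The Schur stack is a topological object. Let $\omega=0$, and let $Y^\circ\subset Y$ be the image of the locus where $W$ acts freely. Then $\sP$ is the stack of those local systems on $Y^\circ$ whose local monodromy at each point of $Y$ is the image of a projective module under the Knizhnik--Zamolodchikov functor (Proposition~\ref{prop:top}). For generic $c$ this says only that the monodromy around each reflection hypersurface satisfies the Hecke relation.

\subsection{The correspondence}

Define the de Rham functor by $\DR(M)(Q)=Q\otimes^L_{\sH}M$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $c$ be arbitrary.
\begin{enumerate}
\item[(i)] If $M$ is a complex with holonomic cohomology then $\DR(M)$ is constructible. It is perverse if and only if $M$ is concentrated in degree zero.
\item[(ii)] The de Rham functor is an equivalence
\[
\DR\colon D^b_{\rh}(\sH_{\omega,c}(X,W))\stackrel{\sim}{\longrightarrow}D^b_{\mathrm{cs}}(\sP)
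\]
from complexes with regular holonomic cohomology to constructible complexes of $\sP$-modules.
\item[(iii)] It restricts to an equivalence between regular holonomic $\sH_{\omega,c}(X,W)$-modules and perverse $\sP$-modules.
\end{enumerate}
\end{thm}

The perversity condition in (iii) is the ordinary one for all $c$. This is so even though the duality of holonomic $\sH$-modules is not exact in general.

\subsection{Reduction to $\dd$-modules}

The classical proof uses resolution of singularities. That tool is not available here, because modules over Cherednik algebras cannot be pulled back along arbitrary equivariant blow-ups. Instead we embed $Y$, \'etale locally, in an affine space $\A^m$, and use the generator $P$ to construct a functor $\Psi$ to $\dd_{\A^m}$-modules. The key fact is Theorem~\ref{thm:Psi}: \emph{the functor $\Psi$ is exact and faithful, preserves holonomicity, and intertwines the de Rham functors.} In Section~\ref{sec:reg} we show that it also detects regularity. The comparison theorem for $\sH$ then follows from the classical one, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:RH} by induction on supports.

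The argument needs two foundational facts: holonomic modules have finite length, and they are preserved by push-forward along open embeddings. In \cite{BET} these are proved under a condition on $c$, and it is reported there that Losev can prove the first in general. We include proofs for all $c$ (Corollary~\ref{cor:length} and the appendix). We do not use the main theorems of \cite{LoB}, whose proof has a gap, as explained in \cite{BET}.

\subsection{Applications}

Theorem~\ref{thm:main} shows that regular holonomic modules depend on $c$ only through monodromy. For example, let $X=C^n$ for a curve $C$, let $W=S_n$, and let $\operatorname{Re}c\ge0$. Then the category depends only on $e^{2\pi\sqrt{-1}c}$, and Galois conjugate values give semilinearly equivalent categories (Example~\ref{ex:A}). Applied to bimodules, the correspondence also gives information about \emph{all} modules.

\begin{thm}\label{thm:Morita}
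Let $W\subset GL(\h)$ be a complex reflection group. Suppose that the categories $\mc{O}$ of $H_c(\h,W)$ and $H_{c'}(\h,W)$ have projective generators $P$ and $P'$ such that $\KZ(P')\cong\KZ(P)\otimes\chi$ for some character $\chi$ of the braid group. Then $H_c(\h,W)$ and $H_{c'}(\h,W)$ are Morita equivalent.
\end{thm}

In particular, the theorem applies whenever there is an equivalence of categories $\mc{O}$ intertwining the $\KZ$ functors, such as those of \cite{Ro,LoD}. Earlier Morita equivalences, for regular parameters and in type $A$, are found in \cite{BEG,BC,GS}.

\subsection{Earlier work}

The previous topological results closest to ours concern $\mc{O}$-coherent modules. The functor $\KZ$ of \cite{GGOR} records monodromy on $Y^\circ$. It was globalized in \cite{Et} and shown to be essentially surjective in \cite{LoH,ThK}. Wilcox \cite{Wi} studied the connections induced on the other strata, and McGerty \cite{McG} defined microlocal $\KZ$ functors in type $A$.

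We use the local description of $\sH$ due to Bezrukavnikov and Etingof \cite{BE}, and the analysis of modules supported on a stratum in \cite[\S8]{BET}. Modules over a linear stack are a standard device; see \cite{DP}. The appendix adapts the method of slopes and Gr\"obner fans for $\dd$-modules \cite{La,ACG}.

\subsection{Notation}

Modules are left modules and quasi-coherent unless stated otherwise. We write $D^b(\sH)$ for the bounded derived category of such modules, and $D^b_{\hol}(\sH)$ for the subcategory of complexes with holonomic cohomology. Sheaves of vector spaces are taken in the analytic topology, and constructibility refers to algebraic stratifications.

For $\dd$-modules on a smooth variety $Z$ we put $\DR_Z(N)=\Omega_Z^{\an}\otimes^L_{\dd}N$ and use the following results \cite[Chapters 3--7]{HTT}. On holonomic complexes, $\DR_Z$ is constructible, conservative and $t$-exact for the perverse $t$-structure. Regular holonomic complexes are stable under direct images, local cohomology and tensor products. On them, $\DR_Z$ commutes with direct images and local cohomology, and is an equivalence onto the constructible derived category.

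\section{Sheaves of Cherednik algebras}

In this section we describe the local models for $\sH$ and the modules supported on a stratum.

\subsection{Conventions}

We follow \cite[\S2]{BET}. In particular $X$ is separated and is covered by $W$-stable affine open sets. A reflection is a pair $(s,Z)$, where $Z$ is a component of $X^s$ of codimension one. Let $\lambda_s$ be the eigenvalue of $s$ on the conormal bundle of $Z$, let $f_Z$ be a local equation of $Z$, and put $\gamma_s=2c(s,Z)/(1-\lambda_s)$. For $\omega=0$, the sheaf $\sH$ is generated by $\mc{O}_X\rtimes W$ and the Dunkl operators
\[
D_v=v+\sum_{(s,Z)}\gamma_s\frac{v(f_Z)}{f_Z}(s-1)
\]
attached to local vector fields $v$. An invariant vector field is tangent to each $Z$, so it lies in $\sH$.

For $\omega=\sum a_i[\mc{L}_i]$, with $\mc{L}_i$ line bundles on $Y$ and $a_i\in\C$, one glues copies of this sheaf by conjugation by $\prod g_i^{a_i}$. Here the $g_i$ are transition functions of the $\mc{L}_i$. We fix this presentation. Some such choice is needed to speak of regularity at infinity, because conjugation by $e^g$ is an automorphism of $\dd$.

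The order filtration has $\gr\sH=\mc{O}_{T^*X}\rtimes W$. A coherent module $M$ is \emph{holonomic} if its singular support $\Ss(M)\subset T^*X$ is isotropic; this agrees with Losev's definition by \cite[\S2.6]{BET}. Recall that every subvariety of an isotropic subvariety is isotropic \cite[Proposition~1.3.30]{CG}.

\subsection{Category $\mc{O}$}

Let $\h$ be a faithful representation of a finite group $G$, and let $H_\h=H_c(\h,G)$ be the rational Cherednik algebra. It is generated by $G$, the linear functions $\h^*$ and the Dunkl operators $\h$. For a reflection $s$, let $\alpha_s\in\h^*$ be an equation of $\h^s$. We use two versions of category $\mc{O}$:
\begin{itemize}
\item $\Op$ consists of the finitely generated \emph{right} modules on which $\h$ acts locally nilpotently;
\item $\Om$ consists of the finitely generated \emph{left} modules on which $\h^*$ acts locally nilpotently.
\end{itemize}
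We recall the following from \cite{GGOR,BE}. Both are highest weight categories with finitely many simple objects. Objects of $\Op$ are finite over $\C[\h]$, and projective objects are filtered by direct summands of $\Delta=H_\h/\h H_\h$. The restricted dual $E\mapsto E^\vee$ is an anti-equivalence $\Om\to\Op$, and
\begin{equation}\label{eq:dual}
(Q\otimes_{H_\h}E)^*=\Hom(Q,E^\vee),\qquad Q\in\Op,\ E\in\Om .
\end{equation}
So if $P$ is a projective generator of $\Op$, then $\End(P)$ is a finite-dimensional algebra of finite global dimension, and $P\otimes_{H_\h}-$ identifies $\Om$ with the category of finite-dimensional $\End(P)$-modules.

\begin{lem}\label{lem:point}
Let $P$ be a projective generator of $\Op$. Let $E$ be a non-zero $H_\h$-module on which $\C[\h]$ acts locally finitely. Then $P\otimes_{H_\h}E\neq0$ and $\Tor_i^{H_\h}(P,E)=0$ for $i>0$. The same holds over any extension field of $\C$.
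\end{lem}

\begin{proof}
All projective generators have the same indecomposable summands, so we may use the standard one. The Euler vector field has the form $\eu=\sum y_ix_i+z$, where $y_i\in\h$ and $x_i\in\h^*$ are dual bases and $z$ is central in $\C G$. Left multiplication by $\eu$ is an endomorphism of the right module $\Delta_n=H_\h/\h^nH_\h$. On $\h^kH_\h/\h^{k+1}H_\h$ its eigenvalues are those of $z-k$. Hence, for fixed $a$, the generalized $a$-eigenspace $P_a\subset\Delta_n$ is independent of $n\gg0$.

For $Q\in\Op$, the space $\Hom(P_a,Q)$ is the generalized $a$-eigenspace of $\eu$ on $Q$. So $P_a$ is projective. The sum $P$ of the $P_a$, over the eigenvalues $a$ of $z$, surjects onto $\Delta$ and is therefore a generator.

Suppose that $E$ is finitely generated. Then it is finite over $\Sym\h$. By the Artin--Rees lemma, the inverse system
\[
\Tor_i^{H_\h}(\Delta_n,E)=\Tor_i^{\Sym\h}(\Sym\h/\h^n\Sym\h,E)
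\]
is pro-zero for $i>0$. It has the eventually constant system $\Tor_i(P_a,E)$ as a direct summand, so this group vanishes. The annihilator of $E$ in $\Sym\h$ is stable under $\operatorname{ad}\eu$, hence homogeneous. Thus the origin lies in the support of $E$ over $\Sym\h$, and $E/\h E\ne0$. This space is a quotient of $P\otimes E$.

In general $E$ is a union of finitely generated submodules. The vanishing of $\Tor_i$ passes to the union. Hence $P\otimes-$ is exact on such modules, and non-vanishing follows too.
\end{proof}

\subsection{Charts}

\begin{defn}
A \emph{chart} $(U,G,\kappa)$ consists of a subgroup $G\subset W$, a $G$-stable affine open set $U\subset X$, and an equivariant \'etale map $\kappa\colon U\to\h$ to a linear representation of $G$, such that:
\begin{enumerate}
\item[(a)] $W_u=G_{\kappa(u)}$ for all $u\in U$;
\item[(b)] the fixed loci $S=U^G$ and $U^g$, for $g\in G$, are non-empty and connected.
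\end{enumerate}
A chart also includes trivializations of the $\mc{L}_i$ on $U/G$.
\end{defn}

By (a), the maps $U/G\to\h/G$ and $\phi\colon U/G\to Y$ are \'etale, with $U=\h\times_{\h/G}U/G$ and $W\times_GU=X\times_YU/G$. By (b), $c$ gives a parameter for $(\h,G)$, and
\[
H:=H_c(U,G)=\mc{O}(U)\otimes_{\C[\h]}H_\h .
\]
The algebra $\phi^*\sH$ is a matrix algebra over $H$; see \cite{BE} and \cite[\S3.3]{BET}. So we have a restriction functor $M\mapsto M|_U$ to $H$-modules, with right adjoint $\phi_*$. Both functors are exact because $\phi$ is flat and affine. Holonomicity can be checked on charts covering $Y$.

For a second chart $(U_1,G_1,\kappa_1)$, flat base change gives the Mackey formula
\begin{equation}\label{eq:Mackey}
(\phi_*K)|_{U_1}=\bigoplus_{w\in G_1\backslash W/G}(\phi_w)_*\big((wK)|_{U_1\cap wU}\big),
\end{equation}
where $\phi_w\colon(U_1\cap wU)/(G_1\cap wGw^{-1})\to U_1/G_1$ is the natural map.

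\begin{lem}\label{lem:closed}
Let $Z\subset Y$ be closed and non-empty. There is an affine open set $Y_1$ meeting $Z$, and a chart in $X_1=\pi^{-1}(Y_1)$, such that $S$ is closed in $X_1$ and $Z\cap Y_1\subset\pi(S)$. Moreover, every $\sH|_{Y_1}$-module $M$ supported on $\pi(S)$ is a natural direct summand of $\phi_*(M|_U)$. The same holds for sheaves on $Y_1^{\an}$ supported on $\pi(S)$.
\end{lem}

\begin{proof}
Choose $x\in\pi^{-1}(Z)$ with $G=W_x$ of minimal order. Let $C$ be the component of $X^G$ through $x$, and let $\tilde G$ be its stabilizer in $W$. Then $\tilde G$ normalizes $G$, and $Wx\cap C=\tilde Gx$. Since $C$ is connected, the tangent spaces at the points of $\tilde Gx$ are all isomorphic to $\h=T_xX$ as $G$-modules. By interpolation and averaging, there is a $G$-equivariant map $\kappa$ to $\h$ that is defined and \'etale near $\tilde Gx$.

Remove the fixed loci of the elements of $W\setminus G$. Remove also those components of $X^G$ and of the sets $\kappa^{-1}(\h^g)$ that do not contain $C$. We obtain a chart on a $\tilde G$-stable affine neighbourhood $U$ of $\tilde Gx$, with $S=U\cap C$. Choose an affine neighbourhood $Y_1$ of $\pi(x)$ in $\pi(U)\setminus\pi(C\setminus S)$, and replace $U$ by $U\cap X_1$. Then $S$ is closed in $X_1$. The minimality of $|G|$ gives $Z\cap Y_1\subset\pi(S)$.

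The map $U/\tilde G\to Y_1$ is \'etale and bijective over $\pi(S)$. So it is an isomorphism over every infinitesimal neighbourhood of $\pi(S)$. Hence $M$ is the submodule of invariants for the deck transformations $\tilde G/G$ acting on $\phi_*(M|_U)$. The argument for sheaves is the same.
\end{proof}

We call such a chart \emph{closed} in $X_1$. Taking $Z$ to be a point shows that the sets $\pi(S)$ cover $Y$.

\subsection{Modules supported on the fixed locus}\label{sec:S}

Fix a chart. Write $\h=\h^G\oplus\h_G$ and $\uH=H_c(\h_G,G)$, so that $H_\h=\dd(\h^G)\otimes\uH$. Let $\mf{m}\subset\C[\h_G]$ be the ideal of the origin. It generates the ideal $I\subset\mc{O}(U)$ of $S$. Fix a projective generator $\uP$ of $\Op$ for $\uH$, and put $A=\End(\uP)$.

Since $\kappa$ is \'etale, it identifies $\mc{O}(U)/I^n$ with $\mc{O}(S)\otimes\C[\h_G]/\mf{m}^n$. So an $H$-module supported on $S$ is the same as a $\dd(S)\otimes\uH$-module on which $\mf{m}$ acts locally nilpotently. As an $\uH$-module it is a union of objects of $\Om$. Therefore
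\begin{equation}\label{eq:supp}
K\longmapsto\uP\otimes_{\uH}K
\end{equation}
is an equivalence from $H$-modules supported on $S$ to $\dd(S)\otimes A$-modules. The radical of $A$ kills every simple object. Thus the simple modules supported on $S$ are the products $N\boxtimes E$, with $N$ a simple $\dd(S)$-module and $E\in\Om$ simple.

\begin{defn}
An $H$-module supported on $S$ is \emph{elementary} if it has finite length and, in each composition factor $N\boxtimes E$, the module $N$ is regular holonomic.
\end{defn}

Elementary modules are holonomic, since $\Ss(N\boxtimes E)\subset\Ss(N)\times T_0^*\h_G$.

\begin{lem}\label{lem:change}
The class of elementary modules does not depend on $\kappa$ or on the trivializations of the $\mc{L}_i$.
\end{lem}

\begin{proof}
Let $K=N\boxtimes E$ be simple. The subspace $K^I$ killed by $I$ is a non-zero finite multiple of $N$. So it suffices to compare the $\dd(S)$-module structures on $K^I$.

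Let $v=\sum a_i\partial_i$ be an invariant vector field on $U$, written in linear coordinates adapted to $\h^G\oplus\h_G$. Let $\bar v$ be its restriction to $S$; every vector field on $S$ arises in this way. Since $s$ multiplies $v(\alpha_s)$ by $\lambda_s$, we have
\[
\sum_iD_i\,a_i=v+\dv(v)+\sum_s\gamma_s\frac{v(\alpha_s)}{\alpha_s}(\lambda_ss-1)
\]
in $H$. The coefficients $a_i$ in the directions of $\h_G$ lie in $I$. So the left side acts on $K^I$ as the element $\bar v+\dv(\bar v)$ of $\dd(S)$.

Changing $\kappa$ multiplies the $\alpha_s$, and the volume forms on $U$ and $S$, by units. Changing the trivializations adds to $v$ a linear combination of logarithmic derivatives of units. Hence two structures on $K^I$ differ by a form $\sum z_j\,d\log u_j$, with $z_j\in\C G$ and $u_j\in\mc{O}(S)^\times$. Both structures commute with $G$, so by averaging we may take the $z_j$ central. On each isotypic component, the two structures then differ by a rank one connection with regular singularities.
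\end{proof}

Finally, on a chart we put
\[
P_\h=\Omega_{\h^G}\boxtimes\uP,\qquad P=P_\h\otimes_{\C[\h]}\mc{O}(U)=P_\h\otimes_{H_\h}H .
\]
Here $P_\h$ is a projective generator of $\Op$ for $H_\h$, and $P$ is a right $H$-module on which $A$ acts by endomorphisms.

\section{The Schur stack}

In this section we define the target of the de Rham functor.

\subsection{Lisse modules}

Let $\sH^{\an}=\mc{O}_{Y^{\an}}\otimes_{\mc{O}_Y}\sH$. A right $\sH^{\an}$-module on an open subset of $Y^{\an}$ is \emph{lisse} if it is $\mc{O}$-coherent. By means of a chart, the germs of lisse modules at $\pi(x)$ are identified with the germs at $0$ of lisse modules for $H_c(T_xX,W_x)$.

\begin{lem}\label{lem:germ}
Analytification is an equivalence from $\Op$ to the category of germs at $0$ of lisse modules for $H_\h$.
\end{lem}

\begin{proof}
By \cite[Theorem~2.3]{BE}, completion at $0$ is an equivalence from $\Op$ to the modules over the completed algebra that are finite over $\C[[\h]]$. Its inverse takes $\eu$-finite vectors. Completion is exact and faithful on germs. So it suffices to show that every $\eu$-finite vector in the completion $\widehat Q$ of a germ $Q$ lies in $Q$.

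Choose a surjection $(\mc{O}^{\an}_0)^r\to Q$. Lift the action of $-\eu$ to an operator $\theta+B$, where $\theta$ is the Euler derivation and $B$ is a convergent matrix. The generalized eigenspaces of this operator on the truncations of $\C[[\h]]^r$ stabilize. So every generalized eigenvector in $\widehat Q$ lifts to one in $\C[[\h]]^r$.

By induction on the size of a Jordan block, it remains to show that a formal solution of $(\theta+B-a)u=u'$ converges when $u'$ does. In homogeneous components the equation reads
\[
(k+B_0-a)u_k=u'_k-\sum_{j\ge1}B_ju_{k-j}.
\]
For large $k$ the inverse of $k+B_0-a$ has norm at most one. The norms of $B_k$ and $u_k'$ on the unit ball grow at most exponentially. By induction, so do the norms of the $u_k$.
\end{proof}

\begin{defn}
The \emph{Schur stack} $\sP$ assigns to an open set $V\subset Y^{\an}$ the category of lisse modules on $V$ whose germ at every point is projective in the category of germs of lisse modules.
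\end{defn}

The Schur stack of a chart $(U,G)$ is $\phi^{-1}\sP$.

\begin{prop}\label{prop:gen}
On a chart, the germ of $P^{\an}$ at every point is a projective generator. If $\sS=\mc{E}nd(P^{\an})$, then $\sS|_S$ is the constant sheaf $A$.
\end{prop}

\begin{proof}
Let $u\in U$, and translate $\kappa(u)$ to the origin. By Lemma~\ref{lem:germ}, the germ at $u$ comes from an object $Q$ of $\Op$ for $(\h,G_u)$. An object $E$ of $\Om$ for $(\h,G_u)$ corresponds to an $H$-module $\tilde E$ supported on the orbit $Gu$. We have
\[
Q\otimes E=P\otimes_H\tilde E=P_\h\otimes_{H_\h}\tilde E,
\]
since these tensor products depend only on a formal neighbourhood of the orbit. By Lemma~\ref{lem:point} this functor of $E$ is exact and faithful. By \eqref{eq:dual}, $Q$ is a projective generator. If $u\in S$ then $Q=P_\h$, and the last claim follows from Lemma~\ref{lem:germ}.
\end{proof}

\subsection{Modules over the Schur stack}

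A \emph{$\sP$-module} $\mc{F}$ is a morphism of $\C$-linear stacks from $\sP$ to sheaves of vector spaces. Thus it consists of linear functors $Q\mapsto\mc{F}(Q)$ from $\sP(V)$ to sheaves on $V$, together with transitive isomorphisms $\mc{F}(Q)|_{V'}\cong\mc{F}(Q|_{V'})$. These form an abelian category, in which kernels and cokernels are computed objectwise.

On a chart, Proposition~\ref{prop:gen} shows that every object of $\sP$ is locally a direct summand of a finite multiple of $P^{\an}$. Hence $\mc{F}\mapsto\mc{F}(P^{\an})$ is an equivalence with sheaves of $\sS$-modules. Its inverse sends $\mc{G}$ to $Q\mapsto\mc{H}om(P^{\an},Q)\otimes_{\sS}\mc{G}$.

For a local homeomorphism $\phi$, the functor $\phi^{-1}$ has an exact left adjoint $\phi_!$ and a right adjoint $\phi_*$. Both are computed objectwise. It follows that there are enough injectives, namely products of direct images of injective $\sS$-modules from charts. It also follows that $\phi^{-1}$ preserves injectives. So the values of an injective $\sP$-module are flabby, and $R\phi_*$ is computed objectwise too.

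\begin{defn}
An object $\mc{F}\in D^b(\sP)$ is \emph{constructible} if there is a finite algebraic stratification of $Y$ along which the cohomology sheaves of every $\mc{F}(Q)$ are locally constant of finite rank. It is \emph{perverse} if, in addition, every $\mc{F}(Q)$ is perverse. We write $D^b_{\mathrm{cs}}(\sP)$ for the category of constructible objects.
\end{defn}

It suffices to check these conditions on $\mc{F}(P^{\an})$ for finitely many charts covering $Y$. Indeed, any stratification of $U/G$ is refined by the pull-back of a stratification of $Y$.

\subsection{The de Rham functor}

An $\sH$-module $M$ defines the $\sP$-module $Q\mapsto Q\otimes_{\sH}M$, where $\sH$ and $M$ are pulled back to the analytic topology. Every module has a finite locally projective resolution \cite[\S3.1]{BET}. So there is a left derived functor
\[
\DR\colon D^b(\sH)\longrightarrow D^b(\sP),\qquad\DR(M)(Q)=Q\otimes^L_{\sH}M .
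\]
It commutes with restriction to open sets and to charts.

\section{Reduction to $\dd$-modules}

In this section we fix a chart and construct the functor $\Psi$.

\subsection{The functor $\Psi$}

Choose generators $f=(f_1,\dots,f_m)$ of $\mc{O}(U)^G$, and use them to regard $U/G$ as a closed subvariety of $\A^m$. Let $\sD=\dd(\A^m)$, with coordinates $t_j$. For an $H$-module $M$ put
\[
M_f=M[\tau_1,\dots,\tau_m]\,e^{\sum\tau_jf_j}.
\]
This is the $H\otimes\sD$-module $M[\tau]$ on which $\mc{O}(U)\rtimes G$ acts on coefficients and
\[
y\mapsto y+\sum_j\tau_j\partial_y(f_j)\quad(y\in\h),\qquad t_j\mapsto f_j+\frac{\partial}{\partial\tau_j},\qquad\partial_{t_j}\mapsto-\tau_j .
\]
It is the direct image of $M$ under the graph of $f$, and it makes sense for any tuple of invariant functions. Define
\[
\Psi(M)=P\otimes_HM_f,\qquad T=\Psi(H).
\]
Then $\Psi(M)$ is a $\sD\otimes A$-module, and $\Psi(M)=T\otimes_HM$. The left $H$-module $H_f$ is free on the monomials in $\tau$. Hence
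\begin{equation}\label{eq:T}
T=\sD\otimes_{\C[t]}P\quad\text{as a $\sD$-module},\qquad T/(\tau)T=P\quad\text{as a right $H$-module}.
\end{equation}

\begin{thm}\label{thm:Psi}
\begin{enumerate}
\item[(i)] The functor $\Psi$ is exact and faithful. It commutes with $R\Gamma_Z$ for every closed $Z\subset U/G$.
\item[(ii)] If $M$ is holonomic then so is $\Psi(M)$.
\item[(iii)] There is a natural $A$-equivariant isomorphism $\DR(M)(P^{\an})\cong\DR_{\A^m}\Psi(M)$ for $M\in D^b(H)$.
\item[(iv)] Let $\bar f=f|_S$. If $K$ is supported on $S$ then $\Psi(K)\cong\bar f_+(\uP\otimes_{\uH}K)$, naturally and $A$-equivariantly.
\end{enumerate}
\end{thm}

\begin{proof}
Part (i). For $g\in\C[t]$, the commuting operators $g(t)$ and $g(f)$ on $M_f$ differ by a locally nilpotent operator. So $T\otimes_HH[g(f)^{-1}]=T[g^{-1}]$. By the \v Cech complex, $T\otimes^L_H-$ commutes with localization and local cohomology. It remains to show that $T\otimes^L_HM$ is non-zero and concentrated in degree zero for every non-zero module $M$. We do this in three steps.

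\emph{Step 1: $M$ is supported at a closed point.} Each $\Tor_i(T,M)$ is a $\sD$-module supported at a point, so it is free over $\C[\tau]$. By \eqref{eq:T} we get
\[
\Tor_i^H(T,M)/(\tau)=\Tor_i^H(P,M)=\Tor_i^{H_\h}(P_\h,M),
\]
and Lemma~\ref{lem:point} applies. This step is valid over any algebraically closed extension of $\C$.

\emph{Step 2: $M$ is $\mf{p}$-local and $\mf{p}$-power torsion for a prime $\mf{p}\subset\C[t]$.} Let $k$ be an algebraic closure of the residue field $\C(\mf{p})$. Let $z\in\A^m(k)$ be the tautological point, and let $d=\dim\C[t]/\mf{p}$. The localization of $k\otimes_\C\C(\mf{p})$ at $z$ is a regular local ring of dimension $d$. Hence $R\Gamma_z(k\otimes_\C\C(\mf{p}))$ is non-zero and concentrated in degree $d$.

Every $\mf{p}$-local, $\mf{p}$-power torsion module is a union of modules of finite length over $\C[t]_{\mf{p}}$. So on such modules $R\Gamma_z(k\otimes-)$ is concentrated in degree $d$, and $H^d_z(k\otimes-)$ is exact and faithful. Therefore
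\[
H^d_z\big(k\otimes\Tor_i(T,M)\big)=\Tor_i\big(k\otimes T,\,H^d_z(k\otimes M)\big),
\]
and Step 1 over $k$ gives the claim.

\emph{Step 3: $M$ is arbitrary.} Suppose that $i>0$ is maximal with $\Tor_i(T,M)\ne0$. Let $\mf{p}$ be an associated prime of this $\C[t]$-module. Then
\[
R\Gamma_{\mf{p}}(T\otimes^LM)_{\mf{p}}=T\otimes^LR\Gamma_{\mf{p}}(M_{\mf{p}})
\]
has non-zero cohomology in degree $-i$. But $R\Gamma_{\mf{p}}(M_{\mf{p}})$ lies in non-negative degrees, and Step 2 applies to its cohomology modules. This is a contradiction, so $\Psi$ is exact. If $\mf{p}$ is an associated prime of $M$, then $\Psi(M)_{\mf{p}}$ contains $\Psi(\Gamma_{\mf{p}}M_{\mf{p}})$, which is non-zero by Step 2.

Part (ii). Choose a good filtration on $M$, and filter $M_f$ by giving each $\tau_j$ degree one. Give $\Psi(M)$ the filtration by the images of $P\otimes F_kM_f$. Since $p\otimes yn=py\otimes n$, the module $\gr\Psi(M)$ is a quotient of
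\[
P\otimes_{\mc{O}(U)}\Big((\gr M)[\tau]\Big/\big(y+\textstyle\sum_j\tau_j\partial_y(f_j):y\in\h\big)\Big).
\]
This is finite over $\mc{O}(U)[\tau]$, hence over $\C[t,\tau]$. So $\Psi(M)$ is coherent. Its singular support lies in the image of
\[
\Lambda=\{(u,\tau):(u,-\textstyle\sum\tau_jdf_j)\in\Ss(M)\}
\]
under the finite map $(u,\tau)\mapsto(f(u),-\tau)$. The symplectic forms of $T^*U$ and $T^*\A^m$ have the same pull-back to $U\times\A^m$. So the image of $\Lambda$ is isotropic.

Part (iii). By \eqref{eq:T},
\[
\DR_{\A^m}(T)=\Omega^{\an}_{\A^m}\otimes_{\C[t]}P=P^{\an},
\]
using the standard volume form. We check that the right $H$-actions agree. This is clear for $\mc{O}(U)\rtimes G$. For $y\in\h$, we have in $T$
\[
(p\otimes1)y=py\otimes1+\sum_j\partial_{t_j}\big(p\,\partial_y(f_j)\otimes1\big).
\]
So for a holomorphic function $g$, the operator $y$ sends $p\,g(f)$ to $py\,g(f)-p\,\partial_y(g(f))$. This is its action on $P^{\an}$. Now apply $-\otimes^L_HM$.

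Part (iv). The functions $\bar f_j\in\mc{O}(S)$ act on $K$ as in Section~\ref{sec:S}, and $f_j-\bar f_j$ acts locally nilpotently. Multiplication by $\exp\sum\tau_j(f_j-\bar f_j)$ is therefore an isomorphism
\begin{equation}\label{eq:exp}
K_f\cong K_{\bar f}.
\end{equation}
Hence $\Psi(K)=\Omega_S\otimes_{\dd(S)}(\uP\otimes_{\uH}K)_{\bar f}$. This is the direct image of $\uP\otimes_{\uH}K$ under the closed embedding $\bar f$.
\end{proof}

\subsection{First consequences}

\begin{cor}\label{cor:length}
Holonomic $\sH$-modules have finite length.
\end{cor}

\begin{proof}
On each chart, $\Psi$ embeds the lattice of submodules of $M|_U$ into that of a holonomic $\sD$-module. Finitely many charts cover $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
By Theorem~\ref{thm:Psi}(ii) and (iii), the complex $\DR(M)(P^{\an})$ is constructible on each chart. It is perverse if and only if $\Psi(M|_U)$ is concentrated in degree zero. By Theorem~\ref{thm:Psi}(i), this holds if and only if $M|_U$ is concentrated in degree zero.
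\end{proof}

Every $Q\in\Op$ has a finite projective resolution. So $Q^{\an}\otimes^L_HM$ is constructible on each chart for all $Q\in\Op$ and all holonomic $M$. This includes the naive de Rham complex $\Omega_X^{\an}\otimes^L_{\sH}M$ when $\omega=0$.

\section{Regular holonomic modules}\label{sec:reg}

In this section we show that $\Psi$ detects regularity, and we deduce the comparison theorem. We use Theorem~\ref{thm:open} of the appendix, which says that push-forward along open embeddings preserves holonomicity.

\subsection{Criteria for regularity}

On a chart, let $i\colon S\to U$ be the inclusion. The cohomology groups $H^k(i^!M)=\Ext^k_{\C[\h_G]}(\C,M)$ are $\dd(S)$-modules. The following is the definition of \cite[\S7.4]{BET}, written in charts.

\begin{defn}
A complex $M\in D^b_{\hol}(\sH)$ is \emph{regular} if the $\dd(S)$-modules $H^k(i^!(M|_U))$ are regular holonomic for every chart and every $k$.
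\end{defn}

\begin{lem}\label{lem:elem}
Let $(U',G',\kappa)$ be a chart contained in $(U,G,\kappa)$, with the same map $\kappa$. Let $\phi\colon U'/G'\to U/G$ be the natural map. If $K$ is an elementary module on $U'$, then $\Psi(\phi_*K)$ is regular holonomic.
\end{lem}

\begin{proof}
We mark the objects attached to $U'$ by a prime. The functors $\Psi$ and $\phi_*$ are exact, and every simple object of $\Om$ for $\uH'$ is a quotient of $\uH'/\uH'\mf{m}'$. So we may assume that
\[
K=N\boxtimes(\uH'/\uH'\mf{m}')=(H'/H'I')\otimes_{\dd(S')}N,
\]
with $N$ regular holonomic.

The module $P_\h$ is filtered by summands of $\Delta$. By right exactness, it suffices to show that $\Delta\otimes_{H_\h}(\phi_*K)_f$ is regular holonomic. Let $Q$ be the right $H'$-module $\Delta\otimes_{\C[\h]}\mc{O}(U')$, and put $\bar f=f|_{S'}$. By the projection formula and \eqref{eq:exp},
\[
\Delta\otimes_{H_\h}(\phi_*K)_f=Q\otimes_{H'}K_f=(Q/QI')\otimes_{\dd(S')}N_{\bar f}=H^0\bar f_+(\mc{V}\otimes N).
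\]
Here $\mc{V}$ is the connection on $S'$ with $Q/QI'=\Omega_{S'}\otimes\mc{V}$.

We have $\Delta=\C G\otimes\C[\h]$, and the Dunkl operators kill $\C G$. For $y\in\h^{G'}$,
\[
\partial_y=D_y-\sum_{s\notin G'}\gamma_s\frac{\alpha_s(y)}{\alpha_s}(s-1).
\]
So $\mc{V}$ is a trivial bundle with connection $d+\sum_{s\notin G'}B_s\,d\log\alpha_s$, where the $B_s$ are constant matrices; compare \cite{BE,Wi}. These $\alpha_s$ are units on $S'$. Hence $\mc{V}$ is regular, and so is $H^0\bar f_+(\mc{V}\otimes N)$.
\end{proof}

Let $\mc{R}$ be the Serre subcategory of $\sH$-modules generated by the modules $\phi_*K$, with $K$ an elementary module on some chart.

\begin{thm}\label{thm:reg}
Fix a family of charts such that the sets $\pi(S)$ cover $Y$. For $M\in D^b_{\hol}(\sH)$ the following are equivalent.
\begin{enumerate}
\item[(a)] The modules $H^k(i^!(M|_U))$ are regular holonomic for each chart of the family.
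\item[(b)] The cohomology modules of $M$ lie in $\mc{R}$.
\item[(c)] The complex $\Psi(M|_U)$ is regular holonomic for each chart of the family.
\end{enumerate}
In particular, each of these conditions is equivalent to the regularity of $M$.
\end{thm}

\begin{proof}
(b)$\Rightarrow$(c). Since $\Psi$ is exact, it suffices to treat a module $\phi_*K$ with $K$ elementary on a chart $(U,G,\kappa)$. Restrict it to a chart $(U_1,G_1,\kappa_1)$ of the family and apply \eqref{eq:Mackey}. The summand indexed by $w$ vanishes unless $U_1$ meets $wS$. In that case $wGw^{-1}\subset G_1$, and $U_1\cap wU$ is a chart for $wGw^{-1}$ by means of either $w\kappa$ or $\kappa_1$. The restriction of $wK$ is elementary for the first map. By Lemma~\ref{lem:change} it is elementary for the second. Now apply Lemma~\ref{lem:elem}.

(c)$\Rightarrow$(a). The module $\Psi(H^k_S(M|_U))=H^k_S\Psi(M|_U)$ is regular holonomic. By Theorem~\ref{thm:Psi}(iv), Kashiwara's equivalence and \eqref{eq:supp}, the module $H^k_S(M|_U)$ is elementary. We have $i^!=i^!R\Gamma_S$. Moreover,
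\[
H^k\big(i^!(N\boxtimes E)\big)=N\otimes\Ext^k_{\C[\h_G]}(\C,E).
\]
The last factor is finite-dimensional, since $E^\vee$ is finite over $\C[\h_G]$. This gives (a).

(a)$\Rightarrow$(b). We use Noetherian induction on the support $Z\subset Y$ of $M$. Choose $x\in\pi^{-1}(Z)$ with stabilizer of minimal order. Replacing $x$ by a translate, choose a chart of the family with $x\in S$. Then $M|_U$ is supported on $S$, so
\[
H^k(M|_U)=\varinjlim_n\Ext^k_{\C[\h_G]}(\C[\h_G]/\mf{m}^n,M|_U).
\]
By (a), each term on the right is a regular holonomic $\dd(S)$-module. The left side has finite length over $H$ by Corollary~\ref{cor:length}. In each of its composition factors $N\boxtimes E$, the simple module $N$ is thus a subquotient of a regular holonomic module. So $H^k(M|_U)$ is elementary.

Let $j\colon Y_1\to Y$ be an affine neighbourhood of $\pi(x)$ contained in $\pi(U)$. The map $\phi$ is faithfully flat over $Y_1$. So $j_*j^*H^k(M)$ embeds in $\phi_*K$, where $K$ is the restriction of $H^k(M)$ to $U\cap\pi^{-1}(Y_1)$. Thus $j_*j^*M$ satisfies (b). It is holonomic by Theorem~\ref{thm:open}, so it satisfies (a) by the implications already proved. The cone of $M\to j_*j^*M$ then satisfies (a) and is supported on $Z\setminus Y_1$. By induction it satisfies (b), and hence so does $M$.

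Condition (b) does not depend on the family. Taking the family of all charts gives the last statement.
\end{proof}

It follows that regular holonomic modules form a Serre subcategory, and that a complex is regular if and only if its cohomology modules are. We write $D^b_{\rh}(\sH)$ for the category of such complexes. It is stable under restriction to open sets and charts, and a regular holonomic module supported on $S$ is elementary.

\subsection{The comparison theorem}

For an open embedding $j$ or a chart $\phi$, adjunction gives natural morphisms $\DR\circ j_*\to Rj_*\circ\DR$ and $\DR\circ\phi_*\to R\phi_*\circ\DR$.

\begin{prop}\label{prop:comp}
\begin{enumerate}
\item[(i)] Let $j\colon Y_1\to Y$ be an affine open subset, and let $M\in D^b_{\rh}(\sH|_{Y_1})$. Then $j_*M$ is regular holonomic, and $\DR(j_*M)\cong Rj_*\DR(M)$.
\item[(ii)] Let $(U,G,\kappa)$ be a chart with $S$ closed in $X$, and let $K\in D^b(H)$ have elementary cohomology. Then $\phi_*K$ is regular holonomic, and $\DR(\phi_*K)\cong R\phi_*\DR(K)$.
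\end{enumerate}
\end{prop}

\begin{proof}
Part (i). The functor $j_*$ is exact. It preserves holonomicity by Theorem~\ref{thm:open}, and it preserves $\mc{R}$ because a chart over $Y_1$ is a chart over $Y$. So $j_*M$ is regular.

The comparison morphism is an isomorphism over $Y_1$. Thus we need only show that $R\Gamma_Z\DR(j_*M)=0$ for $Z=Y\setminus Y_1$, and this can be checked on a chart. There $\Psi((j_*M)|_U)$ is regular holonomic by Theorem~\ref{thm:reg}. Its local cohomology along $\phi^{-1}(Z)$ vanishes by Theorem~\ref{thm:Psi}(i). The claim follows from Theorem~\ref{thm:Psi}(iii) and the classical comparison theorem.

Part (ii). Let $K$ be an elementary module. As a sheaf on $X$, the module $\phi_*K$ is $\bigoplus_{w\in W/G}wK$, and each summand has closed support. A good filtration on $K$ induces one on $\phi_*K$, and $\Ss(\phi_*K)=W\cdot\Ss(K)$. So $\phi_*K$ is holonomic, and it lies in $\mc{R}$.

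The map $S\to Y$ is finite. So the stalk of $(\phi_*K)^{\an}$ at $y$ is the direct sum of the stalks of $K^{\an}$ at the points above $y$. The same holds for $R\phi_*\DR(K)$. Hence the comparison morphism is an isomorphism on stalks.
\end{proof}

\section{The Riemann--Hilbert correspondence}\label{sec:RH}

We now prove Theorem~\ref{thm:main}(ii). Part (iii) then follows from parts (i) and (ii).

\subsection{Full faithfulness}

Let $\mc{T}(X)$ be the class of $K\in D^b_{\rh}(\sH)$ such that
\[
\DR\colon\Hom(M,K[k])\longrightarrow\Hom(\DR(M),\DR(K)[k])
\]
is bijective for all $M\in D^b_{\rh}(\sH)$ and $k\in\Z$. It is a thick subcategory. We first treat a chart $(U,G)$, regarded as the ambient variety.

\begin{lem}\label{lem:ff}
Every elementary module lies in $\mc{T}(U)$.
\end{lem}

\begin{proof}
Let $E_0\in\Om$ be the object with $\uP\otimes E_0=A^*$. Since $A$ has finite global dimension, every object of $\Om$ has a finite resolution by summands of multiples of $E_0$. So we may assume that $K=N\boxtimes E_0$, with $N$ regular holonomic. Put $L=\bar f_+N$. Then $\Psi(K)=A^*\otimes L$, and evaluation at $1\in A$ gives a map $\epsilon\colon\Psi(K)\to L$.

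\emph{Step 1: the algebraic side.} By \eqref{eq:T}, the right adjoint of $\Psi$ is
\[
\Psi^R=\Hom_{\sD}(T,-)=\Hom_{\C[t]}(P,-).
\]
It preserves the property of being supported on $S$. On modules supported on $S$, the equivalence \eqref{eq:supp} and Kashiwara's equivalence identify $\Psi$ with the forgetful functor from $\dd(S)\otimes A$-modules to $\dd(S)$-modules. So on these modules $\Psi^R$ is the exact functor $A^*\otimes-$. In particular $\Psi^R(L)=K$, with counit $\epsilon$.

Let $J^\bullet$ be an injective resolution of $L$ over $\sD$. Then $\Gamma_SJ^\bullet$ is a resolution of $L$ by $\sD$-modules that are supported on $S$ and injective over $\C[t]$. These are acyclic for $\Psi^R$, so $R\Psi^R(L)=K$. Therefore $g\mapsto\epsilon\circ\Psi(g)$ is a bijection
\begin{equation}\label{eq:adj1}
\Hom_{D^b(H)}(M,K[k])\cong\Hom_{D^b(\sD)}(\Psi(M),L[k]).
\end{equation}

\emph{Step 2: the topological side.} Identify $\sP$-modules with $\sS$-modules. The forgetful functor to sheaves of vector spaces has the derived right adjoint $R\mc{H}om_\C(\sS,-)$. The complex $\mc{G}=\DR_{\A^m}(L)$ is supported on $S$, where $\sS$ is the constant sheaf $A$. Hence $R\mc{H}om_\C(\sS,\mc{G})=A^*\otimes\mc{G}$.

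Consider the morphism $\DR(K)\to R\mc{H}om_\C(\sS,\mc{G})$ adjoint to $\DR_{\A^m}(\epsilon)$. Its components are the maps $\DR_{\A^m}(\epsilon\circ a)$, for $a$ in a basis of $A$. So it is obtained by applying $\DR_{\A^m}$ to the isomorphism $\Psi(K)\cong A^*\otimes L$, and it is an isomorphism. Therefore forgetting the action of $\sS$ and composing with $\DR_{\A^m}(\epsilon)$ is a bijection
\begin{equation}\label{eq:adj2}
\Hom_{D^b(\sS)}(\DR(M),\DR(K)[k])\cong\Hom_{D^b(\C)}(\DR_{\A^m}\Psi(M),\mc{G}[k]).
\end{equation}

\emph{Step 3: comparison.} By the naturality in Theorem~\ref{thm:Psi}(iii), the bijections \eqref{eq:adj1} and \eqref{eq:adj2} intertwine $\DR$ with $\DR_{\A^m}$. The complexes $\Psi(M)$ and $L$ are regular holonomic, by Theorem~\ref{thm:reg}. So the classical Riemann--Hilbert correspondence gives the result.
\end{proof}

\begin{prop}\label{prop:ff}
The functor $\DR$ is fully faithful on $D^b_{\rh}(\sH)$.
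\end{prop}

\begin{proof}
We show that $K\in D^b_{\rh}(\sH)$ lies in $\mc{T}(X)$, by Noetherian induction on its support $Z$. Choose $j\colon Y_1\to Y$ and a closed chart as in Lemma~\ref{lem:closed}. The modules $H^k(K)|_U$ are elementary, so they lie in $\mc{T}(U)$.

By adjunction and Proposition~\ref{prop:comp}(ii), the modules $\phi_*(H^k(K)|_U)$ lie in $\mc{T}(X_1)$. So do their direct summands $H^k(j^*K)$, and hence so does $j^*K$. By adjunction and Proposition~\ref{prop:comp}(i), we get $j_*j^*K\in\mc{T}(X)$. The cone of $K\to j_*j^*K$ is regular holonomic and is supported on $Z\setminus Y_1$. It lies in $\mc{T}(X)$ by induction, so $K$ does too.
\end{proof}

\subsection{Essential surjectivity}

The category $D^b_{\rh}(\sH)$ has a bounded $t$-structure, so it is idempotent complete \cite{LC}. By Proposition~\ref{prop:ff}, the essential image of $\DR$ is therefore a thick subcategory of $D^b_{\mathrm{cs}}(\sP)$. The same holds over every open subset of $Y$.

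Let $\mc{F}\in D^b_{\mathrm{cs}}(\sP)$, and let $Z$ be the Zariski closure of its support. We show that $\mc{F}$ lies in the essential image, by Noetherian induction on $Z$. Choose $j\colon Y_1\to Y$ and a closed chart as in Lemma~\ref{lem:closed}.

Let $\mc{G}$ be a cohomology sheaf of $j^{-1}\mc{F}$. It is a direct summand of $\phi_*\phi^{-1}\mc{G}$. By Proposition~\ref{prop:gen}, $\phi^{-1}\mc{G}$ is a constructible sheaf of $A$-modules on $S$. Filter it by the powers of the radical of $A$. The quotients are direct sums of sheaves $(\uP\otimes E)\otimes\mc{G}'$, where $E\in\Om$ is simple and $\mc{G}'$ is a constructible sheaf of vector spaces on $S$.

Write $\mc{G}'=\DR_S(N)$ with $N\in D^b_{\rh}(\dd_S)$. By Theorem~\ref{thm:Psi}(iii) and (iv), the complex $\DR(N\boxtimes E)$ has a single cohomology sheaf, which is the sheaf of $A$-modules $(\uP\otimes E)\otimes\mc{G}'$. By Proposition~\ref{prop:comp}(ii), the direct image of this sheaf under $\phi$ lies in the essential image over $Y_1$. The functor $\phi_*$ is exact on sheaves supported on $S$. So $\phi_*\phi^{-1}\mc{G}$ lies in the essential image, and hence so do $\mc{G}$ and $j^{-1}\mc{F}$.

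Write $j^{-1}\mc{F}=\DR(M)$. By Proposition~\ref{prop:comp}(i), we have $Rj_*j^{-1}\mc{F}=\DR(j_*M)$, and this complex is constructible. The cone of $\mc{F}\to Rj_*j^{-1}\mc{F}$ is constructible and is supported on $Z\setminus Y_1$. By induction it lies in the essential image, and therefore so does $\mc{F}$. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Applications}

Throughout this section $\omega=0$.

\subsection{The Schur stack in terms of monodromy}

Let $j\colon Y^\circ\to Y$ be the image of the free locus. Over $Y^\circ$ the sheaf $\sH$ is Morita equivalent to $\dd_{Y^\circ}$. A lisse module $Q$ thus gives a right $\dd_{Y^\circ}$-module, hence a flat connection. Let $\KZ(Q)$ be its local system of horizontal sections.

\begin{prop}\label{prop:top}
The functor $\KZ$ identifies $\sP(V)$ with the category of local systems on $V\cap Y^\circ$ that satisfy the following condition. Near each $\pi(x)\in V$, the local system is isomorphic to $\KZ(Q)$ for a projective object $Q$ of the category $\Op$ of $(T_xX,W_x)$. In particular, $\mc{E}nd(Q)=j_*\mc{E}nd(\KZ(Q))$ for all $Q\in\sP(V)$.
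\end{prop}

\begin{proof}
Both sides are stacks, so it suffices to compare germs. By Lemma~\ref{lem:germ}, we need $\KZ$ to be fully faithful on projective objects for $(\h,G)=(T_xX,W_x)$. If $G$ is generated by reflections, this is \cite[Theorem~5.16]{GGOR}. The hypothesis made there on the dimension of the Hecke algebra always holds \cite{Et2}.

In general, let $G^r\subset G$ be the subgroup generated by reflections. Restriction to $G^r$ preserves projectives, and the free loci of $G$ and $G^r$ differ in codimension at least two. Now take $G/G^r$-invariants in the spaces of homomorphisms.
\end{proof}

Thus the right side of Theorem~\ref{thm:main} is built from the space $Y^{\an}$ and finitely many representations of local braid groups. We make these explicit in two cases.

\begin{example}[Generic parameters]\label{ex:generic}
Let $Z$ be a reflection hypersurface whose pointwise stabilizer $W_Z$ has order $\ell$. For $0\le i<\ell$ put
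\[
q_{Z,i}=\exp\Big(-\frac{2\pi\sqrt{-1}}{\ell}\Big(i+\sum_{1\ne s\in W_Z}\gamma_s(\lambda_s^i-1)\Big)\Big).
\]
These are the monodromies of the summands of $\Delta$ in rank one.

Suppose that $\Op$ is semisimple at every point of $X$, as it is for $c$ outside a countable union of hyperplanes. Then $\sP$ is the stack of local systems on $Y^\circ$ whose monodromy $m_Z$ around each $\pi(Z)$ satisfies
\[
\prod_{i=0}^{\ell-1}(m_Z-q_{Z,i})=0 .
\]
Indeed, every object of $\Op$ is projective. For a reflection group, every finite-dimensional module over the Hecke algebra lies in the image of $\KZ$ \cite[Theorem~1.1]{LoH}. For a general stabilizer $G$, a local system is a direct summand of the one induced from its restriction to $G^r$.

At $c=0$ the stack $\sP$ is generated by $\pi_*\C$, and $\sS=\pi_*\C_X\rtimes W$. So we recover $W$-equivariant sheaves on $X$.
\end{example}

\begin{remark}\label{rem:wrong}
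Let $X=\C$ and $W=\Z/2\Z$, with $c\notin\frac12\Z$. Then $\sP$ is generated by the two rank one local systems with monodromy $1$ and $q=-e^{2\pi\sqrt{-1}c}$. Consider a rank one local system on $Y^\circ$ with monodromy $\mu$. For $\sP$-modules, the map $j_!\to Rj_*$ fails to be an isomorphism on it exactly when $\mu\in\{1,q^{-1}\}$. For equivariant sheaves it fails exactly when $\mu=\pm1$. So no equivalence between $D^b_{\rh}(\sH)$ and the equivariant constructible derived category can extend the classical equivalence over $Y^\circ$.
\end{remark}

\begin{example}[Symmetric powers of a curve]\label{ex:A}
Let $X=C^n$ for a smooth curve $C$, let $W=S_n$, and let $\operatorname{Re}c\ge0$. Put $q=-e^{2\pi\sqrt{-1}c}$. The stabilizers are products of symmetric groups, and the Hecke relation is $(m-1)(m-q)=0$.

For each Young subgroup, the Verma module of the trivial representation is projective, since its lowest weight has minimal real part. Its monodromy is the character $m\mapsto q$. Parabolic induction preserves projectives and commutes with $\KZ$ \cite[\S2]{Sh}. The classes of the induced modules correspond to the permutation characters, so they span the rational Grothendieck group. Hence every indecomposable projective is a summand of one of them; compare \cite{Ro}.

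Thus $\sP$ consists of the local systems on the configuration space of $C$ whose local monodromy is a summand of a sum of $q$-permutation modules. The stalks of $\sS$ are, up to Morita equivalence, tensor products of $q$-Schur algebras.

Now let $\operatorname{Re}c'\ge0$, and let $\sigma$ be a field automorphism of $\C$ with $\sigma(e^{2\pi\sqrt{-1}c})=e^{2\pi\sqrt{-1}c'}$. Twisting coefficients by $\sigma$ carries one Schur stack to the other. By Theorem~\ref{thm:main}, the categories of regular holonomic modules for $c$ and $c'$ are $\sigma$-linearly equivalent. This applies, for instance, to $c=1/d$ and $c'=a/d$ with $a>0$ prime to $d$.
\end{example}

\subsection{Morita equivalences}

\begin{proof}[Proof of Theorem~\ref{thm:Morita}]
Let $\h^\circ$ be the free locus, and put $R=\dd(\h^\circ)\rtimes W$. We regard $H_c=H_c(\h,W)$ and $H_{c'}$ as subalgebras of $R$. The algebra $H_c^{\mathrm{op}}$ is again a rational Cherednik algebra. Its Dunkl embedding is the transpose of that of $H_c$, conjugated by a product of complex powers of the $\alpha_s$ \cite[\S4.2]{ThH}. This changes $\KZ$ only by a character. So we may assume that $P$ and $P'$ are right modules.

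Every character of the braid group is the monodromy of such a product of powers, since the abelianization is freely generated by the loops around the components of the discriminant \cite{BMR}. Conjugating the embedding of $H_{c'}$, we may therefore assume that $\chi$ is trivial. The connections $P|_{\h^\circ}$ and $P'|_{\h^\circ}$ are regular, so we may identify them as right $R$-modules. Let $\Psi_P$ and $\Psi_{P'}$ be the functors of Section~4 for the chart $\h$. They agree on $R$-modules. Put $T=\Psi_P(H_c)$ and $T'=\Psi_{P'}(H_{c'})$; both lie in the right $R$-module $\Psi_P(R)=\Psi_{P'}(R)$.

The algebras $H_c\otimes H_c^{\mathrm{op}}$ and $H_{c'}\otimes H_c^{\mathrm{op}}$ are Cherednik algebras for $(\h\times\h,W\times W)$. Their Schur stacks are generated by $P\boxtimes Q$ and $P'\boxtimes Q$, where $Q$ is a projective generator for the second factor. By Proposition~\ref{prop:top}, these have the same sheaf of endomorphisms. Theorem~\ref{thm:main} now gives an exact equivalence between the two categories of regular holonomic modules. It preserves de Rham complexes and is the identity over the free locus.

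The bimodule $R$ is regular holonomic over both algebras, by Proposition~\ref{prop:comp}(i). Indeed, it is the direct image from the free locus of a sum of regular rank one connections on the graphs of the elements of $W$. The equivalence commutes with this direct image, so it fixes $R$. It therefore takes the sub-bimodule $H_c\subset R$ to an $(H_{c'},H_c)$-sub-bimodule $B\subset R$.

By Theorem~\ref{thm:Psi}(iii) and the classical correspondence, the submodules $\Psi_{P\boxtimes Q}(H_c)$ and $\Psi_{P'\boxtimes Q}(B)$ of $\Psi_{P\boxtimes Q}(R)$ coincide. We have $\Psi_{P\boxtimes Q}=\Psi_Q\circ\Psi_P$, and $\Psi_Q$ is exact and faithful. Hence $\Psi_P(H_c)=\Psi_{P'}(B)$; that is, $T=T'B$.

By symmetry there is an $(H_c,H_{c'})$-sub-bimodule $B'\subset R$ with $T'=TB'$. Then $\Psi_P(B'B)=TB'B=T=\Psi_P(H_c)$. Since $\Psi_P$ is exact and faithful, $B'B=H_c$. Similarly $BB'=H_{c'}$. So $B$ and $B'$ define a Morita equivalence.
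\end{proof}

\section{Appendix -- Open embeddings}

Here we prove the following fact, which was used in Section~\ref{sec:reg}. Of the earlier results, the proof uses only Corollary~\ref{cor:length}.

\begin{thm}\label{thm:open}
For every $c$ and every open embedding $j\colon Y_1\to Y$, the functor $Rj_*$ preserves complexes with holonomic cohomology.
\end{thm}

\subsection{Change of filtration}

Let $\h=\h_0\oplus\h_1$ be a decomposition of $G$-modules. Put $\mathbb{V}=\h\oplus\h^*$ and $R=\C[\mathbb{V}]$, and identify $H_\h$ with $R\rtimes G$ as a vector space by the PBW theorem. Let $F$ be the Bernstein degree, for which $\h$ and $\h^*$ have degree one. Let $V$ be the algebra grading in which $\h_1$ has degree $1$, $\h_1^*$ has degree $-1$, and the other generators have degree $0$.

Fix a left ideal $J\subset H_\h$. For real $a\ge0$, let $\ini_aJ\subset R\rtimes G$ be the left ideal spanned by the leading forms of elements of $J$ for the weight $L_a=F+aV$. Define $\ini_{a^\pm}J$ in the same way, breaking ties by $\pm V$. Define $\ini_\infty J$ by ordering first by $V$ and then by $F$. Let $\Lambda_a$, $\Lambda_{a^\pm}$ and $\Lambda_\infty$ be the supports in $\mathbb{V}$ of the quotients of $R\rtimes G$ by these ideals.

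\begin{lem}\label{lem:fan}
If $\Lambda_0$ is isotropic, then so is $\Lambda_a$ for all $0\le a\le\infty$. If $\Lambda_1$ is isotropic, then so is $\Lambda_0$.
\end{lem}

\begin{proof}
\emph{Step 1: we have $\ini_{a'}J=\ini_{a^\pm}J$ for $a'$ close to $a$ on the side $\pm$, and $\ini_{a'}J=\ini_\infty J$ for $a'\gg0$.}
For each of our orders, $\bigoplus_n\ini(J\cap F_{\le n})$ is a left ideal in the Rees algebra of $R\rtimes G$ with respect to $F$. Its Hilbert function does not depend on the order. For the order $a^\pm$, it is generated by the leading forms of finitely many elements of $J$. These elements have the same leading forms for nearby $a'$. This gives an inclusion of ideals, which is an equality by the Hilbert functions. The case $a=\infty$ is the same.

For irrational $a$ we have $\ini_{a^\pm}=\ini_a$. So in the next two steps we take $a$ rational.

\emph{Step 2: if $\Lambda_a$ is isotropic, then so is $\Lambda_{a^\pm}$.}
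The ideal $\ini_{a^\pm}J$ is the initial ideal of $\ini_aJ$ for $\pm V$. So $\Lambda_{a^\pm}$ lies in the limit of $\Lambda_a$ under the symplectic $\C^\times$-action defined by $\pm V$. Let $\mc{Z}\subset\mathbb{V}\times\A^1$ be the closure of this family, with parameter $s$, and let $\varpi$ be the symplectic form. Then $\varpi\wedge ds$ vanishes on $\mc{Z}$. On the normalization of $\mc{Z}$, near a general point of a component of the special fibre, we have $s=u^e$ for a local analytic coordinate $u$. Hence $\varpi\wedge du=0$, and $\varpi$ vanishes on that component.

\emph{Step 3: if $a>0$ and $\Lambda_{a^-}$ is isotropic, or if $a<1$ and $\Lambda_{a^+}$ is isotropic, then $\Lambda_a$ is isotropic.}
Choose a rational $b\in[0,1)$ on the relevant side of $a$. The weight $L_b$ is positive, and $\ini_{a^\pm}J=\ini_b(\ini_aJ)$. Passing to the associated graded module for a positive weight preserves dimension. So for every $V$-graded symplectic subspace $\mathbb{V}'\subset\mathbb{V}$ we have
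\begin{equation}\label{eq:dim}
\dim(\Lambda_a\cap\mathbb{V}')\le\dim(\Lambda_{a^\pm}\cap\mathbb{V}')\le\tfrac12\dim\mathbb{V}' .
\end{equation}

Let $\mu$ be the finite cyclic group whose generator acts in $L_a$-degree $r$ by $e^{\pi\sqrt{-1}r}$. The relations of $H_\h$ are homogeneous modulo $2$. So $\mu$ acts on $H_\h$ by automorphisms, and it acts symplectically on $\mathbb{V}$. Put $\Gamma=G\times\mu$. We claim that the ideal of $\Lambda_a/\Gamma$ in $R^\Gamma$ is closed under the Poisson bracket.

To see this, choose generators $z_i$ of $R^\Gamma$ that are homogeneous for both $F$ and $V$. Write $\{z_i,z_j\}=p_{ij}(z)$. Lift the $z_i$ to $\Gamma$-invariant, $V$-homogeneous elements $\tilde z_i$ of the Rees algebra $\bigoplus_{k\in\Z}(L_a)_{\le2k}H_\h\,\varepsilon^k$. They satisfy $[\tilde z_i,\tilde z_j]\equiv\varepsilon p_{ij}(\tilde z)$ modulo $\varepsilon^2$. So the Rees module of $H_\h/J$, taken modulo $\varepsilon^2$, is a finitely generated $\varepsilon$-flat module over a first order deformation of a polynomial ring. Its reduction modulo $\varepsilon$ has support $\Lambda_a/\Gamma$. The claim is now Gabber's theorem \cite[Theorem~II]{Ga}.

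Let $\Lambda$ be a component of $\Lambda_a$, with generic stabilizer $\Gamma'\subset\Gamma$. At a general point of $\Lambda$, every conormal vector to $\Lambda$ in $\mathbb{V}^{\Gamma'}$ is the differential of a $\Gamma$-invariant function vanishing on $\Lambda_a$. This follows by interpolation along the orbit and averaging. So $\Lambda$ is coisotropic in the $V$-graded symplectic subspace $\mathbb{V}^{\Gamma'}$. By \eqref{eq:dim} it is Lagrangian there.

\emph{Step 4: conclusion.}
By Steps 1 and 2, the set of $a\in[0,\infty)$ with $\Lambda_a$ isotropic is open. By Steps 1 and 3, it is closed under bounded increasing limits, and under decreasing limits that lie in $[0,1)$. Both statements follow, using Step 1 again for $a=\infty$.
\end{proof}

When $\h_1=\h$, the weight $L_1$ is twice the order. So an $H_\h$-module is holonomic if and only if its singular support for the Bernstein filtration is isotropic. This was deduced from \cite{LoB} in \cite{ThH}.

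\subsection{Restriction and integration}

\begin{lem}\label{lem:coker}
Let $M$ be a holonomic module over $H_{\h_0}\otimes\dd(\A^1)$, and let $t$ be the coordinate on $\A^1$. Then $M/tM$ and $M/\partial_tM$ are holonomic over $H_{\h_0}$.
\end{lem}

\begin{proof}
The Fourier transform in $t$ preserves the Bernstein filtration, so it suffices to treat $M/tM$. By right exactness we may assume that $M=H_\h/J$ is cyclic, where $\h=\h_0\oplus\h_1$ and $\h_1=\A^1$. Give $M$ the quotient $V$-filtration, and put $N=\gr_VM=\bigoplus_kN_k$. The Bernstein singular support of $N$ is $\Lambda_\infty$. So $N$ is holonomic by Lemma~\ref{lem:fan}.

By Corollary~\ref{cor:length} and Dixmier's lemma, $\End(N)$ is finite-dimensional. Put $\theta=t\partial_t$. The operator acting by $\theta+k$ on $N_k$ is an endomorphism of $N$. Hence there is a non-zero polynomial $b$ with $b(\theta+k)N_k=0$ for all $k$.

Let $\tau$ be the symbol of $\partial_t$. Then $t\tau$ is nilpotent on $\gr_FN$, so $\Lambda_\infty\subset\{t\tau=0\}$. Each $\gr_FN_k$ is finite over $(\gr H_{\h_0})[t\tau]$, hence over $\gr H_{\h_0}$. Its support lies in the closure of the projection of $\Lambda_\infty$ to $\h_0\oplus\h_0^*$. This projection is isotropic, because $dt\wedge d\tau$ vanishes on $\{t\tau=0\}$. So each $N_k$ is holonomic over $H_{\h_0}$.

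For $k\gg0$ the operator $\theta$ is invertible on $N_k$, so $N_k=tN_{k+1}$. Also $V_{-1}M\subset tM$. Therefore $M/tM$ is a quotient of $V_kM/V_{-1}M$ for $k\gg0$, and it is holonomic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
We work in a chart and use a \v Cech complex. It then suffices to show the following: if $g\in\mc{O}(U)^G$ and $M$ is a holonomic module on $U_g=\{g\ne0\}$, then $M$ is holonomic over $H$.

We claim that an $H$-module $M$ is holonomic if and only if $M_f$ is holonomic over $H_\h\otimes\sD$. The functor $M\mapsto M_f$ is exact and faithful and commutes with unions. So if $M_f$ is finitely generated, then so is $M$. Conversely, a good filtration on $M$ gives a filtration on $M_f$ with $\gr M_f=(\gr M)[\tau]$. Since $\C[\h][t]\to\mc{O}(U)$ is surjective, the map
\[
T^*U\times\A^m\to T^*(\h\times\A^m),\qquad(u,\xi,\tau)\mapsto\big(\kappa(u),f(u);\ \xi+\textstyle\sum\tau_jdf_j,\,-\tau\big)
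\]
is a closed embedding. So the filtration on $M_f$ is good, and $\Ss(M_f)$ is the image of $\Ss(M)\times\A^m$. The embedding pulls the symplectic form back to that of $T^*U$. This proves the claim.

The same argument applies to $U_g$, with the generators $(f,g^{-1})$. So if $M$ is holonomic on $U_g$, then $M'=M_{(f,g^{-1})}$ is holonomic over $H_\h\otimes\dd(\A^{m+1})$. By Lemma~\ref{lem:coker}, the module $M_f=M'/\partial_{t_{m+1}}M'$ is holonomic over $H_\h\otimes\sD$. By the claim, $M$ is holonomic over $H$.
\end{proof}

\begin{thebibliography}{GGOR}

\bibitem[ACG]{ACG} A.~Assi, F.~J.~Castro-Jim\'enez and M.~Granger, \emph{The Gr\"obner fan of an $A_n$-module}, J. Pure Appl. Algebra 150 (2000).

\bibitem[BET]{BET} G.~Bellamy, P.~Etingof and D.~Thompson, \emph{Pull-back and push-forward functors for holonomic modules over Cherednik algebras}, arXiv:2402.18210.

\bibitem[BC]{BC} Yu.~Berest and O.~Chalykh, \emph{Quasi-invariants of complex reflection groups}, Compos. Math. 147 (2011).

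\bibitem[BEG]{BEG} Yu.~Berest, P.~Etingof and V.~Ginzburg, \emph{Cherednik algebras and differential operators on quasi-invariants}, Duke Math. J. 118 (2003).

\bibitem[BE]{BE} R.~Bezrukavnikov and P.~Etingof, \emph{Parabolic induction and restriction functors for rational Cherednik algebras}, Selecta Math. (N.S.) 14 (2009).

\bibitem[BMR]{BMR} M.~Brou\'e, G.~Malle and R.~Rouquier, \emph{Complex reflection groups, braid groups, Hecke algebras}, J. Reine Angew. Math. 500 (1998).

\bibitem[CG]{CG} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem[DP]{DP} A.~D'Agnolo and P.~Polesello, \emph{Morita classes of microdifferential algebroids}, Publ. Res. Inst. Math. Sci. 51 (2015).

\bibitem[Et1]{Et} P.~Etingof, \emph{Cherednik and Hecke algebras of varieties with a finite group action}, Mosc. Math. J. 17 (2017).

\bibitem[Et2]{Et2} P.~Etingof, \emph{Proof of the Brou\'e--Malle--Rouquier conjecture in characteristic zero (after I.~Losev and I.~Marin--G.~Pfeiffer)}, Arnold Math. J. 3 (2017).

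\bibitem[EG]{EG} P.~Etingof and V.~Ginzburg, \emph{Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. 147 (2002).

\bibitem[Ga]{Ga} O.~Gabber, \emph{The integrability of the characteristic variety}, Amer. J. Math. 103 (1981).

\bibitem[GGOR]{GGOR} V.~Ginzburg, N.~Guay, E.~Opdam and R.~Rouquier, \emph{On the category $\mc{O}$ for rational Cherednik algebras}, Invent. Math. 154 (2003).

\bibitem[GS]{GS} I.~Gordon and J.~T.~Stafford, \emph{Rational Cherednik algebras and Hilbert schemes}, Adv. Math. 198 (2005).

\bibitem[HTT]{HTT} R.~Hotta, K.~Takeuchi and T.~Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Birkh\"auser, 2008.

\bibitem[La]{La} Y.~Laurent, \emph{Polyg\^one de Newton et $b$-fonctions pour les modules microdiff\'erentiels}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).

\bibitem[LC]{LC} J.~Le and X.-W.~Chen, \emph{Karoubianness of a triangulated category}, J. Algebra 310 (2007).

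\bibitem[Lo1]{LoH} I.~Losev, \emph{Finite-dimensional quotients of Hecke algebras}, Algebra Number Theory 9 (2015).

\bibitem[Lo2]{LoB} I.~Losev, \emph{Bernstein inequality and holonomic modules}, Adv. Math. 308 (2017); arXiv:1501.01260.

\bibitem[Lo3]{LoD} I.~Losev, \emph{Derived equivalences for rational Cherednik algebras}, Duke Math. J. 166 (2017).

\bibitem[McG]{McG} K.~McGerty, \emph{Microlocal KZ functors and rational Cherednik algebras}, Duke Math. J. 161 (2012).

\bibitem[Ro]{Ro} R.~Rouquier, \emph{$q$-Schur algebras and complex reflection groups}, Mosc. Math. J. 8 (2008).

\bibitem[Sh]{Sh} P.~Shan, \emph{Crystals of Fock spaces and cyclotomic rational double affine Hecke algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[Th1]{ThK} D.~Thompson, \emph{The image of the KZ functor for Cherednik algebras of varieties with finite group actions}, arXiv:1601.01634.

\bibitem[Th2]{ThH} D.~Thompson, \emph{Holonomic modules over Cherednik algebras, I}, J. Algebra 493 (2018).

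\bibitem[Wi]{Wi} S.~Wilcox, \emph{Supports of representations of the rational Cherednik algebra of type $A$}, arXiv:1012.2585.

\end{thebibliography}

\end{document}
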